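\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,lmodern,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\defining}[1]{\textbf{#1}}
\newcommand{\Grid}{\mathsf{Grid}}
\newcommand{\Count}{\mathsf{Count}}
\newcommand{\nxt}{\mathit{next}}
\newcommand{\wit}{\mathit{wit}}
\DeclareMathOperator{\VS}{VS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rank}{rank}

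\title{Compressing Grid Formulas and Exponential Trade-offs\\ for Resolution and Monotone Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Resolution is the proof system underlying modern SAT solvers. The length and the space of a refutation correspond to the time and the memory used by the solver. Beame, Beck, and Impagliazzo [STOC 2012] showed that even a superlinear bound on the space can force a quasipolynomial increase in length. Whether the increase can be exponential has remained open.

We prove that it can. For every constant $c$, we construct formulas of size $\Theta(n)$ with refutations of polynomial length for which every refutation in space $n^c$ has length $2^{\Omega(n/\log^3 n)}$. The exponent is optimal up to the logarithmic factors, and the bound extends to polynomial calculus. We also settle the conjectured size-depth trade-off for monotone circuits: there are functions with monotone circuits of size $S$ for which depth $S^{1-\varepsilon}$ forces exponential size. The second construction adapts the periodic reuse of gadgets by which Grohe, Lichter, Neuen, and Schweitzer compress CFI graphs.
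\end{abstract}

\section{Introduction}

Resolution refutes a formula in conjunctive normal form (CNF) by repeatedly deriving a clause $C\lor D$ from clauses $C\lor X$ and $D\lor\neg X$. It describes the reasoning of clause-learning SAT solvers, and its algebraic extension, polynomial calculus with resolution (PCR), describes Gr\"obner basis computations~\cite{ABRW02}. Resolution is also closely tied to pebbling~\cite{Nor13}, to finite-variable logics~\cite{AD08}, and to monotone circuits~\cite{GGKS20}.

The basic resources of a refutation are its \emph{length}, the number of steps, and its \emph{space}, the number of clauses or monomials kept in memory at the same time. Every unsatisfiable formula with $n$ variables can be refuted in space $\bigO(n)$ and length $2^{\bigO(n)}$ by exhaustive search. A solver, however, stores its entire input and many learned clauses besides. So the relevant question is how much longer a short refutation can become when the space is bounded, but still much larger than the formula.

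For sublinear space, Ben-Sasson and Nordstr\"om~\cite{BN11} proved exponential trade-offs. The first trade-off for superlinear space is due to Beame, Beck, and Impagliazzo~\cite{BBI16}, and Beck, Nordstr\"om, and Tang~\cite{BNT13} extended it to formulas of constant width and to PCR. For formulas of size $n$ with refutations of polynomial length, these methods give a lower bound of $n^{\Omega(\log\log n/\log\log\log n)}$. They use Tseitin formulas on thin grids, which in this range have small-space refutations of length $n^{\bigO(\log n)}$ by divide and conquer. The later trade-off between space and width of Berkholz and Nordstr\"om~\cite{BerN20} concerns space that exceeds the number of variables, but not the size of the formula. Thus it remained possible that polynomial length always implies quasipolynomial length in linear space. We show that, on the contrary, bounding the space can force almost the length of exhaustive search.

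\begin{theorem}\label{thm:space}
For every constant $c\ge1$ and every field $\FF$, there are CNF formulas $F_n$ of constant width and size $\Theta(n)$ that have resolution refutations of length $n^{\bigO(c)}$, but for which every refutation in space at most $n^c$, in resolution or in PCR over $\FF$, has length $2^{\Omega(n/\log^3 n)}$.
\end{theorem}

The construction also works for superpolynomial space (see Corollary~\ref{cor:space}).

Trade-offs in which one resource is restricted to a value above its worst-case bound are called \emph{supercritical}. Our second result is such a trade-off for monotone circuits, where depth $\bigO(n)$ suffices for every monotone function in $n$ variables. It was conjectured in~\cite{GGKS20,FGI21,FPR22} that a function can have monotone circuits of size $S$ and yet need much larger ones in depth $S^{\varepsilon}\gg n$, for a constant $\varepsilon>0$ (see the discussion in~\cite{GMRS25}). G\"o\"os, Maystre, Risse, and Sokolov~\cite{GMRS25} obtained an exponential increase in size for $S=n^{\bigO(\log n)}$ and depth $n^{\bigO(1)}$, and left depth $S^\varepsilon$ open. De Rezende, Fleming, Janett, Nordstr\"om, and Pang~\cite{dRFJNP25} reached depth $S^{\varepsilon}$ with a polynomial increase in size. We obtain an exponential increase for every exponent below~$1$.

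\begin{theorem}\label{thm:depth}
For every $\varepsilon>0$ there is a $\delta>0$ such that the following holds for all sufficiently large $n$ and all $S$ with $n^{1/\delta}\le S\le 2^{n^{\delta/2}}$. Some function in at most $n$ variables has a monotone circuit of size at most $S$, but all its monotone circuits of depth at most $S^{1-\varepsilon}$ have size at least $2^{n^\delta}$.
\end{theorem}

\paragraph{Techniques.}
Our starting point for Theorem~\ref{thm:depth} is the compression of Grohe, Lichter, Neuen, and Schweitzer~\cite{GLNS23}. They take the CFI construction~\cite{CFI92}, a system of parity constraints, on a long grid with $k$ rows, and they reuse its gadgets periodically. The periods are nearly coprime, so that few gadgets occur in many combinations, and a player who sees only a few of them gains little from the reuse. The depth trade-offs of~\cite{dRFJNP25} refine this construction. Our formulas for Theorem~\ref{thm:space} resemble it in that variables recur periodically along a grid.

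For Theorem~\ref{thm:space}, we start from a formula all of whose refutations mention many variables at some moment. We split each variable into a sum of $k$ \emph{shares}. Saying anything about a variable now takes $2^{\Omega(k)}$ clauses. But so does writing down the formula, and for this reason the substitution method of~\cite{BN11} does not reach superlinear space. We instead express each clause by a Tseitin system on a grid with $k$ rows, whose charges reuse the shares with coprime periods. Every combination of shares occurs exactly once, so the total charge vanishes if and only if the clause is satisfied. This takes only $\bigO(k^3)$ constraints, and a few edges of the grid reveal only a few shares. Expanding a product into products of shares in order to hide it is familiar from private circuits~\cite{ISW03}.

We then project a refutation of the new formula to a refutation of the original one, in the spirit of~\cite{BN11,BNT13} and using the Fourier description of parity constraints~\cite{BGIP01,BI10}. This shows that, at some moment, many disjoint blocks of variables are each touched by a wide monomial. Playing several wide monomials in one configuration against a random restriction is an idea from~\cite{BBI16,BNT13}. There the number of such monomials is at most logarithmic, whereas here the number of blocks is almost linear.

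For Theorem~\ref{thm:depth}, the $k$ rows have coprime periods and together determine a position in a very long grid, as in~\cite{GLNS23}. The difference is that we do not fix in advance which columns are identified. There is a small pool of columns, and each points to its successor. The result is an instance of the sink-of-DAG principle of local search~\cite{JPY88}; pointers were also used for supercritical trade-offs in~\cite{BT24,GMRS25}. We pass to circuits by a variant of the lifting theorem of~\cite{GGKS20}.

\section{Preliminaries}

We write $[\ell]=\{1,\dots,\ell\}$ and $[0,\ell]=\{0,\dots,\ell\}$. Logarithms are binary. For a vector $b$, let $|b|$ be the number of its nonzero entries. A clause is a disjunction of literals over distinct variables, and its \defining{width} is the number of these literals. A $w$-CNF formula has clauses of width at most $w$. The \defining{size} $|\varphi|$ of a CNF formula is its number of clauses, and $\var(\cdot)$ denotes the set of variables of a clause or formula.

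\paragraph{Resolution.}
A \defining{resolution refutation} of $\varphi$ is a sequence $\mathcal M_0,\dots,\mathcal M_T$ of sets of clauses, called \defining{configurations}, where $\mathcal M_0=\emptyset$ and $\mathcal M_T$ contains the empty clause. Each step erases a clause, adds a clause of $\varphi$, or adds the resolvent of two clauses in the configuration. The \defining{length} is $T$, the \defining{space} is $\max_t|\mathcal M_t|$, and the \defining{width} is the largest width of a clause. The \defining{variable space} is the largest number of distinct variables in a configuration, and $\VS(\varphi)$ is its minimum over all refutations of $\varphi$.

We also allow a clause to be weakened by additional literals. Such steps can be eliminated without increasing any of these measures. Resolution is \defining{implicationally complete}: if a set of clauses implies a clause $D$, and $r$ variables are involved altogether, then $D$ has a derivation of length $2^{\bigO(r)}$ over these variables.

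\paragraph{Polynomial Calculus.}
In PCR over a field $\FF$, every variable $z$ has a twin $\bar z$. A clause is represented by the monomial that has a factor $\bar z$ for each literal $z$ and a factor $z$ for each literal $\neg z$. Configurations are sets of polynomials. A step erases a polynomial or adds one of the following: the monomial of a clause of $\varphi$, an axiom $z^2-z$ or $z+\bar z-1$, a linear combination of two polynomials in the configuration, or the product of such a polynomial with a variable or twin. A refutation leads from $\emptyset$ to a configuration containing $1$. Its \defining{length} is the number of steps, and its \defining{space} is the largest number of distinct monomials in a configuration.

A resolution refutation in $n$ variables of length $T$ and space $s$ translates, step by step, into a PCR refutation of length $\bigO(nT)$ and space $s+\bigO(1)$~\cite{ABRW02}.

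\paragraph{Monotone Circuits and Sunflowers.}
A \defining{monotone circuit} consists of input gates and of AND and OR gates of fan-in two. Its \defining{size} is the number of gates. The \defining{depth} of a gate is the length of a longest path from an input to it, and the depth of the circuit is that of its output gate.

A family $\mathcal S$ of at least two subsets of a finite set $\Gamma$ is an \defining{$\eta$-robust sunflower} with \defining{core} $K=\bigcap\mathcal S$ if a uniformly random $Z\subseteq\Gamma$ contains $A\setminus K$ for some $A\in\mathcal S$ with probability greater than $1-\eta$.

\begin{lemma}[\cite{ALWZ21,Rao20}; in this form in \cite{CKR22}]\label{lem:sunflower}
There is a constant $c_0$ such that, for all $j\ge1$ and $0<\eta\le1/2$, every family of at least $(c_0\log(j/\eta))^j$ sets of size $j$ contains an $\eta$-robust sunflower.
\end{lemma}

\section{Pebbling Formulas and Variable Space}

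This section provides the formulas to which we apply the construction of Section~\ref{sec:grid}. We first record the well-known fact that variable space is a semantic measure.

\begin{lemma}\label{lem:semantic}
Let $Y_0,\dots,Y_T\subseteq\var(\varphi)$, and let $\Phi_t$ be a Boolean function that depends only on $Y_t$. Suppose that $\Phi_0$ is identically true, that $\Phi_T$ is identically false, and that each $\Phi_t$ follows from $\Phi_{t-1}$ and the clauses $C$ of $\varphi$ with $\var(C)\subseteq Y_t$. Then $\VS(\varphi)\le\max_t|Y_{t-1}\cup Y_t|$.
\end{lemma}

\begin{proof}
Suppose the memory holds a CNF formula for $\Phi_{t-1}$ over $Y_{t-1}$. Add the clauses of $\varphi$ over $Y_t$, derive a CNF formula for $\Phi_t$ over $Y_t$ by implicational completeness, and erase the rest.
\end{proof}

The \defining{pebbling formula} of a directed acyclic graph with a unique sink has one variable for each vertex. It states that a vertex is true if all its predecessors are, and that the sink is false. Its variable space is at least the black-white pebbling price of the graph~\cite{Ben09,BN11}. The graphs of Gilbert and Tarjan~\cite{GT78} therefore give the following result (see also~\cite{Nor13}).

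\begin{lemma}[\cite{GT78,Ben09,BN11}]\label{lem:pebbling}
For all sufficiently large $m$, there is a directed acyclic graph with $\Theta(m)$ vertices, in-degree at most $2$, and a unique sink whose pebbling formula $\psi$ satisfies $\VS(\psi)=\Omega(m/\log m)$.
\end{lemma}

A \defining{base formula} is an unsatisfiable $3$-CNF formula without the empty clause in which every variable occurs in at most three clauses.

\begin{lemma}\label{lem:base}
For all sufficiently large $m$, there is a base formula $\varphi$ of size $\Theta(m)$ that has a resolution refutation of length $\bigO(m)$ and width at most $3$, and that satisfies $\VS(\varphi)=\Omega(m/\log m)$.
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma~\ref{lem:pebbling}. If a variable $X$ occurs $r\ge2$ times, replace its occurrences by copies $X_1,\dots,X_r$ and add the clauses $\neg X_i\lor X_{i+1}$, with indices modulo $r$. The result $\varphi$ is a base formula. It is a Horn formula, so unit propagation refutes it in linear length and width at most $3$.

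Now take any refutation of $\varphi$ and identify the copies of each variable. Every clause of $\varphi$ becomes a clause of $\psi$ or a tautology. So the configurations become functions as in Lemma~\ref{lem:semantic}, and of two consecutive sets of variables one contains the other. Hence $\VS(\psi)\le\VS(\varphi)$.
\end{proof}

\section{Compressed Grid Formulas}\label{sec:grid}

Throughout this section, we fix a base formula $\varphi$ with $m$ clauses, a prime $q\in\{2,3\}$, and an integer $k\ge60$. We set $d\coloneqq\lfloor k/15\rfloor\ge4$.

\subsection{Basic Construction}

We first define a system of equations over $\ZZ_q$. Its variables are called \defining{unknowns}, to distinguish them from Boolean variables.

For every $X\in\var(\varphi)$ there are $k$ unknowns $x_{X,0},\dots,x_{X,k-1}$, the \defining{shares} of $X$. We denote their sum by $\sigma_X$. We pad every clause of $\varphi$ to exactly three literals with the constant $\bot$. For a literal $L$ and $i\in[0,k-1]$, we put
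\[
L^{(i)}\coloneqq
\begin{cases}
x_{X,i} & \text{if } L=\neg X,\\
\mathbf 1_{i=0}-x_{X,i} & \text{if } L=X,\\
\mathbf 1_{i=0} & \text{if } L=\bot,
\end{cases}
\]
and we put $L^{(k)}\coloneqq0$. The sum $\val(L)\coloneqq\sum_iL^{(i)}$ equals $\sigma_X$, $1-\sigma_X$, or $1$, respectively. An assignment $x$ to all shares \defining{satisfies} a clause if $\val(L)=0$ for one of its literals $L$, and \defining{violates} it otherwise. We say that $x$ \defining{represents} $\alpha\colon\var(\varphi)\to\{0,1\}$ if $\sigma_X=\alpha(X)$ for all $X$. In that case, $x$ and $\alpha$ satisfy the same clauses.

Let $G$ be the grid with rows $[0,k-1]$ and columns $[0,k(k+1)-1]$, with its edges oriented arbitrarily. For $y\in\ZZ_q^{E(G)}$ and $u\in V(G)$, let $\partial y(u)$ be the sum of $y$ over the edges leaving $u$ minus the sum over the edges entering $u$. For a clause $C=L_1\lor L_2\lor L_3$ of $\varphi$, the \defining{charge} of the vertex $(i,j)$ is
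\[
\ch_C(i,j)\coloneqq L_1^{(i)}\cdot L_2^{(j\bmod k)}\cdot L_3^{(j\bmod(k+1))}.
\]
Along a row, the three factors are reused with periods $1$, $k$, and $k+1$. By the Chinese Remainder Theorem,
\begin{equation}\label{eq:total}
\sum_{u\in V(G)}\ch_C(u)=\val(L_1)\val(L_2)\val(L_3).
\end{equation}
As $q$ is prime, the total charge is zero if and only if $x$ satisfies $C$.

\begin{definition}[Compressed Grid Formula]
For every clause $C$ of $\varphi$, take a vector $y_C$ of new unknowns indexed by $E(G)$, and consider the equations
\begin{equation}\label{eq:system}
\partial y_C(u)=\ch_C(u)\qquad(C\in\varphi,\ u\in V(G)).
\end{equation}
Write every unknown $z$ as the sum modulo $q$ of four Boolean variables $z_1,\dots,z_4$, its \defining{bits}. The \defining{encoding} of a constraint on a set of unknowns has one clause for each assignment to their bits that violates the constraint, namely the clause excluding this assignment. The formula $\Grid_k(\varphi)$ consists of the encodings of the equations~\eqref{eq:system}.
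\end{definition}

An equation involves at most four edges and three shares. So $\Grid_k(\varphi)$ is a $28$-CNF formula with $\Theta(mk^3)$ clauses and variables. We partition the unknowns into at most $4m$ \defining{blocks}: the block of a variable $X$ consists of its shares, and the block of a clause $C$ consists of the entries of $y_C$.

\begin{lemma}\label{lem:upper}
If $\varphi$ has a resolution refutation of length $\ell$ and width at most $3$, then $\Grid_k(\varphi)$ has one of length $\ell\cdot2^{\bigO(k)}$ and width $\bigO(k)$.
\end{lemma}

\begin{proof}
Suppose two constraints imply a third, and $\bigO(k)$ unknowns are involved altogether. By implicational completeness, the encoding of the third can be derived from the other two encodings in length $2^{\bigO(k)}$ and width $\bigO(k)$. In this way we derive, for every clause $D$ of the given refutation, the constraint $P_D$ stating that $x$ satisfies $D$. It involves at most $3k$ shares.

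For $C\in\varphi$, add up the $k^2(k+1)$ equations of $C$ one at a time, going down each column in turn. Each partial sum involves at most $3k$ shares and at most $k+1$ edges, because the edges between processed vertices cancel. By~\eqref{eq:total}, the full sum is equivalent to $P_C$. If $D$ is the resolvent of $D_1$ and $D_2$ on $X$, then $P_{D_1}$ and $P_{D_2}$ imply $P_D$, since $\sigma_X$ and $1-\sigma_X$ are not both zero. Weakening is immediate. For the empty clause $D$, the encoding of $P_D$ is the empty clause.
\end{proof}

\subsection{Local Evaluation on Compressed Grids}

Let $\FF$ be an algebraically closed field of characteristic different from $q$, and let $\omega\in\FF$ be a primitive $q$-th root of unity. We consider $\FF$-valued functions of the unknowns. Every such function is a unique linear combination of the \defining{characters} $\omega^{\lambda}$, where $\lambda$ is a linear form in the unknowns. The \defining{degree of $f$ in a block} $B$, written $\deg_Bf$, is the largest number of unknowns of $B$ occurring in one of the characters in the expansion of $f$. A function that depends on at most $r$ unknowns of $B$ has degree at most $r$ in $B$. Moreover, $\deg_B(f+g)\le\max(\deg_Bf,\deg_Bg)$ and $\deg_B(fg)\le\deg_Bf+\deg_Bg$. We name blocks by their variables and clauses.

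If $x$ violates $C$, then the equations of $C$ have no solution $y_C$. Our aim is to make sense of the statement ``$f=0$ on all solutions'' nevertheless, provided that $f$ has small degree in $C$.

For $\pi\in\ZZ_q^{V(G)}$, let $\nabla\pi$ assign $\pi(u)-\pi(v)$ to the edge oriented from $u$ to $v$. Then $\langle\nabla\pi,y\rangle=\langle\pi,\partial y\rangle$. We call $\nabla\pi$ a \defining{gradient} with \defining{potential} $\pi$. The gradients form a group, and the potential of a gradient is unique up to an additive constant. A row or column of $G$ is \defining{$b$-free} if $b\in\ZZ_q^{E(G)}$ is zero on all edges within it.

\begin{lemma}\label{lem:potential}
Every gradient $b$ with $|b|<k$ has a unique potential $\pi_b$ that vanishes on all $b$-free rows and columns. The support of $\pi_b$ meets at most $|b|$ rows and at most $|b|$ columns. If $b,b'$ are gradients with $|b|+|b'|<k$, then $\pi_{b+b'}=\pi_b+\pi_{b'}$.
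\end{lemma}

\begin{proof}
At most $|b|$ rows and at most $|b|$ columns are not $b$-free. In particular, there are a free row and a free column. A potential of $b$ is constant on each free row and on each free column. These constants agree, because every row meets every column. This proves the first two assertions. For the last one, some row is both $b$-free and $b'$-free, and hence $(b+b')$-free. The two potentials $\pi_{b+b'}$ and $\pi_b+\pi_{b'}$ of $b+b'$ both vanish on this row, so they are equal.
\end{proof}

For every gradient $b$ with $|b|\ge k$, we fix an arbitrary potential $\pi_b$. For an assignment $x$ to the shares, a clause $C\in\varphi$, and $b\in\ZZ_q^{E(G)}$, we evaluate the charges at $x$ and set
\[
e_{x,C}(b)\coloneqq
\begin{cases}
\omega^{\langle\pi_b,\ch_C\rangle} & \text{if $b$ is a gradient},\\
0 & \text{otherwise}.
\end{cases}
\]
For gradients $b$ and $b'$, we have
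\begin{equation}\label{eq:mult}
e_{x,C}(b+b')=e_{x,C}(b)\,e_{x,C}(b')\qquad\text{if $x$ satisfies $C$ or $|b|+|b'|<k$.}
\end{equation}
In the first case the total charge is zero, so the choice of potentials does not matter. The second case follows from Lemma~\ref{lem:potential}.

For a tuple $a=(a_C)_{C\in\varphi}$ of vectors in $\ZZ_q^{E(G)}$, put $\chi_a\coloneqq\omega^{\sum_C\langle a_C,y_C\rangle}$ and $e_x(a)\coloneqq\prod_Ce_{x,C}(a_C)$. We call $a$ a gradient if all its components are. Every function can be written uniquely as $f=\sum_af_a\chi_a$, where the $f_a$ depend only on the shares. Let $\supp(f)$ be the set of all $a$ for which $f_a$ is not the zero function. Then $\deg_Cf\le r$ means that $|a_C|\le r$ for all $a\in\supp(f)$. We define the linear functional
\[
E_x[f]\coloneqq\sum_af_a(x)\,e_x(a).
\]

\begin{definition}[Null Function]
A function $f$ is \defining{$x$-null} if $E_x[f\chi_{-a}]=0$ for all $a\in\supp(f)$. It is \defining{$x$-light} if $\deg_Cf\le d$ for every clause $C\in\varphi$ violated by $x$.
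\end{definition}

\begin{lemma}\label{lem:multiples}
Let $f$ be $x$-light and $x$-null, and suppose $\deg_Cg\le2d$ for every clause $C\in\varphi$ violated by $x$. Then $E_x[fg]=0$.
\end{lemma}

\begin{proof}
Since $x$ is fixed, we may assume by linearity that $g=\chi_b$. Then $E_x[fg]=\sum_af_a(x)e_x(a+b)$. This is zero unless $a^*+b$ is a gradient for some $a^*\in\supp(f)$. Fix such an $a^*$. We claim that
\[
e_x(a+b)=e_x(a-a^*)\,e_x(a^*+b)\qquad\text{for all } a\in\supp(f).
\]
If $a-a^*$ is not a gradient, then neither is $a+b$, and both sides are zero. Otherwise, \eqref{eq:mult} applies to every component, because $|a_C-a^*_C|+|a^*_C+b_C|\le5d<k$ for every violated clause $C$. It follows that $E_x[fg]=e_x(a^*+b)\,E_x[f\chi_{-a^*}]=0$.
\end{proof}

The next lemma says that PCR is sound for this notion as long as all functions are light.

\begin{lemma}\label{lem:sound}
For every assignment $x$ to the shares, the following holds.
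\begin{enumerate}
\item Every linear combination of $x$-light, $x$-null functions is $x$-null.
\item If $f$, $g$, and $fg$ are $x$-light and $f$ is $x$-null, then $fg$ is $x$-null.
\item If $f$ depends only on the unknowns of one equation in~\eqref{eq:system} and is zero whenever this equation holds, then $f$ is $x$-null.
\item The constant $0$ is $x$-null, and the constant $1$ is not.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h$ is $x$-light and $a\in\supp(h)$, then $\chi_{-a}$ is $x$-light. For Part~1, let $h$ be the linear combination and apply Lemma~\ref{lem:multiples} to each summand with the multiplier $\chi_{-a}$. For Part~2, let $h=fg$ and apply it to $f$ with the multiplier $g\chi_{-a}$.

For Part~3, let the equation be $\partial y_C(u)=\ch_C(u)$ and put $h\coloneqq\omega^{\partial y_C(u)}-\omega^{\ch_C(u)}$. The first term is $\chi_b$, where $b_C=\nabla\mathbf 1_u$ and all other components are zero. Thus $\supp(h)=\{b,0\}$. Rows avoiding $u$ are $b_C$-free, so $\pi_{\pm b_C}=\pm\mathbf 1_u$ and $e_x(\pm b)=\omega^{\pm\ch_C(u)}$. Also, $e_x(0)=1$. Therefore $E_x[h]=E_x[h\chi_{-b}]=0$, that is, $h$ is $x$-null. Let $g$ be $f/h$ where $h\ne0$, and $0$ elsewhere. Then $f=hg$. All three functions have degree at most $4\le d$ in every clause block, so Part~2 applies.

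Part~4 holds because $\supp(0)=\emptyset$ and $E_x[1]=1$.
\end{proof}

For $\alpha\colon\var(\varphi)\to\{0,1\}$, we call $f$ \defining{$\alpha$-null} if it is $x$-null for every $x$ representing $\alpha$. Although each share is reused at many vertices, a function of small degree cannot detect the sum of the shares.

\begin{lemma}\label{lem:hidden}
Suppose $f$ has degree at most $d$ in the block of $X$ and in the block of every clause containing $X$. If $\alpha$ and $\alpha'$ differ only at $X$ and $f$ is $\alpha$-null, then $f$ is $\alpha'$-null.
\end{lemma}

\begin{proof}
Fix $a^*\in\supp(f)$ and consider the following function of the shares:
\[
h(x)\coloneqq E_x[f\chi_{-a^*}]=\sum_{a\in\supp(f)}f_a(x)\prod_Ce_{x,C}(a_C-a^*_C).
\]
We have $\deg_Xf_a\le d$. The factor of a clause not containing $X$ is independent of the shares of $X$. If $C$ contains $X$, then $|a_C-a^*_C|\le2d$. By Lemma~\ref{lem:potential}, the factor of $C$ is then identically zero or of the form $\omega^{\langle\pi,\ch_C\rangle}$, where $\pi$ does not depend on $x$ and its support meets at most $2d$ rows and $2d$ columns. The share of $X$ used in $\ch_C(i,j)$ is determined by $i$ alone or by $j$ alone, according to the position of $X$ in $C$. So this factor depends on at most $2d$ shares of $X$. As $X$ occurs in at most three clauses, $\deg_Xh\le7d<k/2$.

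Now fix the shares of all other variables in any way consistent with $\alpha$, and let $\xi\in\ZZ_q^k$ denote the shares of $X$. Then $h=\sum_{|c|<k/2}\mu_c\,\omega^{\langle c,\xi\rangle}$ with $\mu_c\in\FF$. Since $f$ is $\alpha$-null, $h$ vanishes on a coset of the subgroup $\{\xi\mid\sum_i\xi_i=0\}$. The difference of two distinct vectors $c$ in the sum has both a zero and a nonzero entry, so it is not a multiple of $(1,\dots,1)$. Hence the characters in the sum are pairwise distinct on this subgroup, and thus linearly independent on the coset. So all $\mu_c$ are zero, and $h$ also vanishes when $\sum_i\xi_i=\alpha'(X)$.
\end{proof}

\section{A Lower Bound for Refutations in Bounded Space}

We now prove Theorem~\ref{thm:space}. We keep the notation of Section~\ref{sec:grid} and fix a PCR refutation $\mathcal M_0,\dots,\mathcal M_T$ of $\Grid_k(\varphi)$ over $\FF$.

We choose a \defining{random substitution} $\rho$ as follows, independently for each unknown $z$. Pick one of the pairs $\{z_1,z_2\}$ and $\{z_3,z_4\}$ uniformly at random, and replace its bits by independent uniform constants from $\{0,1\}$. Replace the other two bits, by some fixed rule, with $\{0,1\}$-valued functions of $z$ such that all four sum to $z$ modulo $q$. This is possible because $q\le3$. Finally, replace each twin $\bar z_i$ by $1-z_i$. Every polynomial $p$ becomes a function $p^\rho$ of the unknowns.

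\begin{definition}[Heavy Block]
A monomial is \defining{wide} in a block $B$ if it contains bits, or twins of bits, of more than $d$ unknowns of $B$. It is \defining{killed} in $B$ if one of its factors belonging to $B$ is set to $0$ by the random constants. The block $B$ is \defining{heavy} at time $t$ if some monomial of $\mathcal M_t$ is wide in $B$ and not killed in $B$.
\end{definition}

If $B$ is not heavy at time $t$, then $\deg_Bp^\rho\le d$ for all $p\in\mathcal M_t$.

\begin{lemma}\label{lem:heavy}
For every outcome of $\rho$, there is a time $t\in[T]$ at which at least $\VS(\varphi)/3$ blocks are heavy.
\end{lemma}

\begin{proof}
Call a variable or clause of $\varphi$ heavy if its block is. Let $Y_t$ consist of the variables that are heavy at time $t$ and of all variables of the clauses that are heavy at time $t$. Define $\Phi_t(\alpha)$ to be true if
\begin{enumerate}[label=(\alph*)]
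\item $\alpha$ satisfies all clauses that are heavy at time $t$, and
\item $p^\rho$ is $\alpha$-null for every $p\in\mathcal M_t$.
\end{enumerate}
We check the assumptions of Lemma~\ref{lem:semantic}. By Lemma~\ref{lem:hidden}, $\Phi_t$ depends only on $Y_t$. The function $\Phi_0$ is identically true since $\mathcal M_0=\emptyset$. The function $\Phi_T$ is identically false by Part~4 of Lemma~\ref{lem:sound}.

Suppose $\alpha$ satisfies $\Phi_{t-1}$ and all clauses of $\varphi$ over $Y_t$. Then (a) holds at time $t$. To verify (b), let $x$ represent $\alpha$. A clause violated by $x$ is heavy neither at time $t-1$ nor at time $t$. Hence $p^\rho$ is $x$-light for all $p\in\mathcal M_{t-1}\cup\mathcal M_t$. For $p\in\mathcal M_{t-1}$, it is also $x$-null by assumption. It remains to consider a polynomial $p$ added in step $t$, for which we use Lemma~\ref{lem:sound}.
\begin{itemize}
\item If $p$ is one of the axioms $z_i^2-z_i$ and $z_i+\bar z_i-1$, then $p^\rho=0$.
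\item If $p$ is the monomial of a clause of $\Grid_k(\varphi)$, then Part~3 applies, because the substituted bits of each unknown sum to that unknown.
\item If $p$ is a linear combination or a product, then Part~1 or Part~2 applies. Here we use that a substituted bit or twin has degree at most $1$ in every block.
\end{itemize}
So $\alpha$ satisfies $\Phi_t$.

Of two consecutive configurations one contains the other, and so the same holds for $Y_{t-1}$ and $Y_t$. Lemma~\ref{lem:semantic} thus yields a $t$ with $|Y_t|\ge\VS(\varphi)$. We have $t\neq 0$ since $Y_0=\emptyset$, and each heavy block contributes at most three variables to $Y_t$.
\end{proof}

\begin{theorem}\label{thm:lifting}
Let $\varphi$ be a base formula with $m$ clauses, let $v=\VS(\varphi)$, and let $k\ge60$. Over every field of characteristic different from $q$, every PCR refutation of $\Grid_k(\varphi)$ of length $T$ and space $s$ satisfies
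\[
T\ge\left(\frac{v}{33m}\cdot\frac{(4/3)^{\lfloor k/15\rfloor}}{s}\right)^{v/3}.
\]
\end{theorem}

\begin{proof}
We may pass to the algebraic closure of the field. Fix a time $t$. A given bit or twin is set to $0$ by the random constants with probability $1/4$, independently for distinct unknowns. So a monomial that is wide in $B$ fails to be killed in $B$ with probability at most $(3/4)^d$. Hence $B$ is heavy at time $t$ with probability at most $\beta\coloneqq s(3/4)^d$. This event depends only on the random choices within $B$, so these events are independent for distinct blocks.

Let $r\coloneqq\lceil v/3\rceil$. The probability that at least $r$ blocks are heavy at time $t$ is at most
\[
\binom{4m}{r}\beta^r\le\left(\frac{4\mathrm em\beta}{r}\right)^r\le\left(\frac{33m\beta}{v}\right)^r.
\]
By Lemma~\ref{lem:heavy} and the union bound over $t\in[T]$, we obtain $T\ge(v/(33m\beta))^r$. This implies the assertion if the base is at least $1$. Otherwise the assertion is trivial.
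\end{proof}

\begin{corollary}\label{cor:space}
Let $\FF$ be any field, let $n$ be sufficiently large, and let $k$ be an integer with $100\log n\le k\le n^{1/4}$. There is a $28$-CNF formula $F$ such that
\begin{enumerate}[label=(\alph*)]
\item $F$ has $\Theta(n)$ clauses and variables,
\item $F$ has a resolution refutation of length $2^{\bigO(k)}$ and width $\bigO(k)$, and
\item every refutation of $F$ in space at most $2^{k/100}$, in resolution or in PCR over $\FF$, has length $2^{\Omega(n/(k^2\log n))}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $q=3$ if $\FF$ has characteristic $2$, and $q=2$ otherwise. Take $\varphi$ from Lemma~\ref{lem:base} with $\Theta(n/k^3)$ clauses, and let $F\coloneqq\Grid_k(\varphi)$. Then (a) holds, and (b) follows from Lemma~\ref{lem:upper}.

For (c), note that $v/m=\Omega(1/\log n)$ and that $(4/3)^{\lfloor k/15\rfloor}\ge2^{k/40}$ for large $k$. So for $s\le2^{k/100}+\bigO(1)$, the base in Theorem~\ref{thm:lifting} is at least $2^{k/100}$. As $v=\Omega(n/(k^3\log n))$, this gives the bound for PCR. For resolution we lose a factor $\bigO(n)$ in the length, which is negligible because $n/k^2\ge\sqrt n$.
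\end{proof}

Choosing $k=\lceil100c\log n\rceil$ proves Theorem~\ref{thm:space}.

\section{A Lower Bound for Monotone Circuits of Bounded Depth}

We turn to Theorem~\ref{thm:depth}. The following notion is the characterization of resolution width from~\cite{AD08}, with a bound on the number of rounds. It plays the part of a robber strategy against $W$ cops.

\begin{definition}[Strategy]
A \defining{$(W,R)$-strategy} for a CNF formula $\psi$ is a chain $\mathcal G_0\subseteq\dots\subseteq\mathcal G_R$ of sets of partial assignments such that
\begin{enumerate}
\item $\mathcal G_0$ contains the empty assignment, and each $\mathcal G_t$ is closed under taking subassignments,
\item no member of $\mathcal G_R$ falsifies a clause of $\psi$, and
\item if $t<R$ and $\gamma\in\mathcal G_t$ assigns fewer than $W$ variables, then for every variable of $\psi$, some extension of $\gamma$ in $\mathcal G_{t+1}$ assigns this variable.
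\end{enumerate}
\end{definition}

\subsection{Reusing Columns}

Let $k,W\ge2$, let $p_1,\dots,p_k\le p$ be distinct primes, and set $N\coloneqq p_1\cdots p_k$. We think of a grid with $k$ rows and $N$ columns in which row $i$ has period $p_i$, and we represent it by a pool of only $2W$ columns. Each column $c\in[2W]$ has the unknowns
\[
\nxt_c\in[2W]\setminus\{c\},\qquad \wit_c\in[k],\qquad r_{c,i}\in\ZZ_{p_i}\quad(i\in[k]).
\]
The residues $r_{c,i}$ give the position of $c$ in the long grid. We require that the position of $\nxt_c$ is one larger, and that row $\wit_c$ witnesses that the position of $c$ is not $N-1$.

An unknown $z$ with values $a_1,\dots,a_h$ is represented by Boolean variables $z_1,\dots,z_{h-1}$. The \defining{code} of $a_j$ sets exactly $z_1,\dots,z_{j-1}$ to true. Let $[z\ne a_j]$ be the clause $\neg z_{j-1}\lor z_j$, where nonexistent variables are omitted. The code of $a$ falsifies $[z\ne a']$ if and only if $a=a'$. If a clause $D$ does not mention $z$, then $D$ follows from the $h$ clauses $D\lor[z\ne a_j]$ by $h-1$ resolution steps. We call this \defining{branching} on $z$.

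\begin{definition}[Counter Formula]
The $6$-CNF formula $\Count$ consists of the clauses
\begin{gather}
[\nxt_c\ne c']\lor[r_{c,i}\ne a]\lor[r_{c',i}\ne a'],\label{eq:step}\\
[\wit_c\ne i]\lor[r_{c,i}\ne-1]\label{eq:end}
\end{gather}
for all distinct $c,c'\in[2W]$, all $i\in[k]$, and all $a,a'\in\ZZ_{p_i}$ with $a'\ne a+1$.
\end{definition}

\begin{lemma}\label{lem:count-upper}
The formula $\Count$ has size $\bigO(W^2kp^2)$ and a resolution refutation of length $\bigO(NW^2kp)$ and width at most $2k+4$.
\end{lemma}

\begin{proof}
The size is clear. For $t=N-1,\dots,0$ and all $c$, we derive $A(c,t)\coloneqq\bigvee_i[r_{c,i}\ne t]$, where $t$ is read modulo $p_i$. The clause $A(c,N-1)$ follows from~\eqref{eq:end} by weakening and branching on $\wit_c$. For $t<N-1$, $c'\ne c$, and $j\in[0,k]$, consider
\[
H_j\coloneqq[\nxt_c\ne c']\lor\bigvee_{i\le j}[r_{c,i}\ne t]\lor\bigvee_{i>j}[r_{c',i}\ne t+1].
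\]
The clause $H_0$ is a weakening of $A(c',t+1)$. For $j\geq 1$, the clause $H_j\lor[r_{c',j}\ne a']$ is a weakening of $H_{j-1}$ if $a'=t+1$, and of a clause~\eqref{eq:step} otherwise. So branching on $r_{c',j}$ yields $H_j$. Having derived $H_k$ for all $c'$, we obtain $A(c,t)$ by branching on $\nxt_c$.

By the Chinese Remainder Theorem, the clauses $A(1,t)$ exclude all $N$ tuples of residues. Branching on $r_{1,k},\dots,r_{1,1}$ gives the empty clause in $\bigO(N)$ further steps.
\end{proof}

\begin{lemma}\label{lem:count-lower}
The formula $\Count$ has a $(W,N-2)$-strategy.
\end{lemma}

\begin{proof}
For a partial assignment $\gamma$, let $U$ be the set of columns of which $\gamma$ assigns some variable. For $t\le N-2$, we put $\gamma$ into $\mathcal G_t$ if there are maps $\theta\colon U\to[2W]$ and $\tau\colon U\cup\theta(U)\to[0,t]$ such that, for all $c\in U$, we have $\tau(\theta(c))=\tau(c)+1$ and $\gamma$ agrees with the codes of
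\[
\nxt_c=\theta(c),\qquad r_{c,i}=\tau(c)\bmod p_i,\qquad \wit_c=\min\{i\mid\tau(c)\not\equiv-1\bmod p_i\}.
\]
The minimum exists because $0\le\tau(c)\le N-2$. Condition~1 is immediate. A clause falsified by $\gamma$ can only have variables from columns in $U$, and the codes above satisfy all such clauses. This gives Condition~2.

For Condition~3, let the requested variable belong to column $c$. If $c\in U$, we read its value off the codes. Otherwise, we first set $\tau(c)\coloneqq0$, unless $\tau(c)$ is already defined. As $|U|<W$, there is a column $c'\notin U\cup\theta(U)\cup\{c\}$. We set $\theta(c)\coloneqq c'$ and $\tau(c')\coloneqq\tau(c)+1\le t+1$, and again read the value off the codes.
\end{proof}

\subsection{From Formulas to Circuits}

We need a version of the lifting theorem of~\cite{GGKS20} that keeps track of depth and whose gadget may be much smaller than the number of variables. The function is the usual one~\cite{GP18,GGKS20}. The proof follows the approximation method with robust sunflowers~\cite{CKR22} and its use in lifting~\cite{LMMPZ22,dRV25}. We give it in full because the exponent in Theorem~\ref{thm:depth} depends on the parameters. The following observation also appears in~\cite{LMMPZ22}.

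\begin{lemma}\label{lem:signs}
Let $\mathcal S$ be an $\eta$-robust sunflower on $\Gamma$ with core $K$. For every $A\in\mathcal S$, prescribe a pattern in $\{0,1\}^{A\setminus K}$. Then a uniformly random $y\in\{0,1\}^\Gamma$ matches none of the patterns with probability less than $\eta$.
\end{lemma}

\begin{proof}
For all-one patterns this is the definition. So it suffices to show that changing all prescribed values at one coordinate $e$ to $1$ does not decrease the probability of failure. Fix $y$ outside $e$, and consider the patterns matched outside $e$. If there is none, or if one of them avoids $e$, then the change has no effect. Otherwise, at most one value of $y(e)$ fails before the change, and exactly one fails after it.
\end{proof}

\begin{lemma}\label{lem:circuit}
There is a constant $c_1$ with the following property. Let $\psi$ be a $6$-CNF formula in $\nu\ge2$ variables that has a resolution refutation of length $\ell$ and width at most $w$, and a $(W,R)$-strategy with $W\ge c_1\log\nu$. Then there is a function $f$ in at most $|\psi|W^{12}$ variables such that
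\begin{enumerate}[label=(\alph*)]
\item $f$ has a monotone circuit of size at most $2\ell W^{2w+2}$, and
\item every monotone circuit for $f$ of depth at most $R/W-1$ has size at least $2^{W-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
M\coloneqq W^2,\quad \Gamma\coloneqq\var(\psi)\times[M],\quad \eta\coloneqq2^{-3W}(\nu M+1)^{-W},\quad \kappa\coloneqq c_0\log(W/\eta).
\]
Then $\kappa=\bigO(W\log(\nu W))$. So for $c_1$ large enough, we have $W\ge12$ and $4\kappa\le M$.

A \defining{selection} is a partial map $\alpha$ from $\var(\psi)$ to $[M]$, viewed as a subset of $\Gamma$. For $y\in\{0,1\}^\Gamma$, let $y[\alpha]$ be the partial assignment $z\mapsto y(z,\alpha(z))$ with domain $\dom\alpha$. The variables of $f$ are the pairs $(C,\alpha)$ with $C\in\psi$ and $\dom\alpha=\var(C)$. We use two kinds of inputs. For a total selection $x$, the input $u_x$ sets $(C,\alpha)$ to $1$ if and only if $\alpha\subseteq x$. For $y\in\{0,1\}^\Gamma$, the input $v_y$ sets $(C,\alpha)$ to $1$ if and only if $y[\alpha]$ satisfies $C$.

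For every clause $D$ of the refutation and every selection $\alpha$ with domain $\var(D)$, we define a gate $g_{D,\alpha}$. In this notation, we tacitly restrict selections with a larger domain to $\var(D)$. For a clause of $\psi$ we take the input $(D,\alpha)$, and for a weakening of $D'$ we take $g_{D',\alpha}$. For the resolvent of $D_1$ and $D_2$ on $z$, we take
\[
g_{D,\alpha}\coloneqq\bigvee_{j\in[M]}\bigl(g_{D_1,\alpha\cup\{(z,j)\}}\land g_{D_2,\alpha\cup\{(z,j)\}}\bigr).
\]
By induction, $g_{D,\alpha}(u_x)=1$ if $\alpha\subseteq x$, and $g_{D,\alpha}(v_y)=0$ if $y[\alpha]$ falsifies $D$. Let $f$ be the function computed for the empty clause. Then (a) holds, and $f(u_x)=1$ and $f(v_y)=0$ for all $x$ and $y$.

For (b), suppose that $f$ has a monotone circuit of depth $\Delta\le R/W-1$ with fewer than $2^{W-1}$ gates. To every gate $g$ we assign a family $\mathcal A_g$ of selections of size at most $W/2$. An input $(C,\alpha)$ receives $\{\alpha\}$. For $g=g_1\lor g_2$, we start from $\mathcal B_g\coloneqq\mathcal A_{g_1}\cup\mathcal A_{g_2}$. For $g=g_1\land g_2$, we start from the family $\mathcal B_g$ of all selections of the form $\alpha_1\cup\alpha_2$ with $\alpha_i\in\mathcal A_{g_i}$. While the current family has at least $\kappa^j$ members of some size $j\in[W]$, Lemma~\ref{lem:sunflower} gives an $\eta$-robust sunflower among them, and we replace it by its core. Each replacement makes the family smaller, so there are at most $(\nu M+1)^W$ replacements. Finally, we discard all members of size greater than $W/2$ and call the result $\mathcal A_g$.

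\begin{claim}\label{cl:nonempty}
The family of the output gate is nonempty.
\end{claim}
\begin{proof}
A uniformly random total selection $x$ contains a selection discarded at a given gate with probability at most $\sum_{j>W/2}(\kappa/M)^j\le2^{1-W}$. So some $x$ contains no discarded selection at all. For this $x$, induction shows that $g(u_x)=1$ implies $\alpha\subseteq x$ for some $\alpha\in\mathcal A_g$. Indeed, $x$ contains a member of $\mathcal B_g$, and passing to a core preserves containment in $x$. Now use $f(u_x)=1$.
\end{proof}

For a partial assignment $\gamma$, let $\rank(\gamma)$ be the least $t$ with $\gamma\in\mathcal G_t$, or $\infty$ if there is none. Consider a replacement of a sunflower $\mathcal S$ by its core $\alpha$, and an assignment $\gamma$ with domain $\dom\alpha$ and $\rank(\gamma)-|\alpha|\le R-W$. For every $\beta\in\mathcal S$, the strategy provides an extension $\gamma_\beta$ of $\gamma$ with domain $\dom\beta$ such that
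\begin{equation}\label{eq:rank}
\rank(\gamma_\beta)-|\beta|\le\rank(\gamma)-|\alpha|.
\end{equation}
We fix these extensions. We call $y$ \defining{exceptional} if, for some replacement and some such $\gamma$, no $\beta\in\mathcal S$ satisfies $y[\beta\setminus\alpha]\subseteq\gamma_\beta$. By Lemma~\ref{lem:signs}, the fraction of exceptional $y$ is at most
\begin{equation}\label{eq:exceptional}
2^{W-1}\cdot(\nu M+1)^W\cdot2^W\cdot\eta<2^{-W}.
\end{equation}

\begin{claim}\label{cl:accept}
Suppose $y$ is not exceptional, $g$ has depth $h$, and $\alpha\in\mathcal A_g$ satisfies $\rank(y[\alpha])\le R-hW$. Then $g(v_y)=1$.
\end{claim}
\begin{proof}
We use induction on $h$. If $g$ is the input $(C,\alpha)$, then $y[\alpha]$ assigns all variables of $C$ and does not falsify $C$. So $g(v_y)=1$.

Let $h\ge1$, so that $\rank(y[\alpha])-|\alpha|\le R-W$. We undo the replacements at $g$ in reverse order and maintain a member $\alpha'$ of the current family, starting with $\alpha$. If $\alpha'$ is the core of the replacement being undone, we put $\gamma=y[\alpha']$ and pass to a member $\beta$ of the sunflower with $y[\beta]=\gamma_\beta$. By~\eqref{eq:rank}, the quantity $\rank(y[\alpha'])-|\alpha'|$ never increases. So $\gamma$ is always one of the assignments considered above, and $\beta$ exists because $y$ is not exceptional.

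We end with some $\beta\in\mathcal B_g$ such that $\rank(y[\beta])\le\rank(y[\alpha])+W\le R-(h-1)W$. If $g$ is an OR gate, then $\beta$ lies in the family of a predecessor, which accepts $v_y$ by induction. If $g$ is an AND gate, then $\beta$ contains a member of the family of each predecessor. Taking subassignments does not increase the rank, so both predecessors accept $v_y$.
\end{proof}

By Claim~\ref{cl:nonempty}, there is a selection $\alpha$ in the family of the output gate. The strategy provides an assignment $\gamma$ with domain $\dom\alpha$ and $\rank(\gamma)\le W\le R-\Delta W$. At least a $2^{-W}$ fraction of all $y$ satisfy $y[\alpha]=\gamma$, and by~\eqref{eq:exceptional} one of them is not exceptional. Claim~\ref{cl:accept} gives $f(v_y)=1$, a contradiction.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
We may assume $\varepsilon<1$. Set $\delta\coloneqq\varepsilon/100$, $p\coloneqq\lfloor n^{1/4}\rfloor$, and $W\coloneqq\lfloor p^{\varepsilon/20}\rfloor$. Let $k$ be the largest integer with $p^{(1+\varepsilon/2)k}\le S$. For large $n$, the bounds on $S$ imply $12/\varepsilon\le k\le W$. By the Prime Number Theorem, there are distinct primes $p_1,\dots,p_k$ with $p/2<p_i\le p$. The resulting formula $\Count$ has at most $p^2$ variables, so Lemmas~\ref{lem:count-upper},~\ref{lem:count-lower}, and~\ref{lem:circuit} apply.

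They yield a function $f$ in $\bigO(p^2W^{15})\le n$ variables with a monotone circuit of size
\[
\bigO\bigl(p^{k+1}W^{4k+13}\bigr)\le p^{k+\varepsilon k/5+3}\le p^{(1+\varepsilon/2)k}\le S.
\]
On the other hand, $N>(p/2)^k$ and the maximality of $k$ give
\[
\frac{N-2}{W}-1\ge p^{(1-\varepsilon/8)k-1}\ge p^{(1-\varepsilon/2)(k+1)}\ge S^{1-\varepsilon}.
\]
Hence every monotone circuit for $f$ of depth at most $S^{1-\varepsilon}$ has size at least $2^{W-1}\ge2^{n^\delta}$.
\end{proof}

\section{Conclusions}

We have shown that no fixed polynomial amount of memory suffices to keep polynomial-length resolution refutations below length $2^{\Omega(n/\log^3 n)}$, even if algebraic reasoning is allowed. The main tool, Theorem~\ref{thm:lifting}, applies to every base formula and turns a lower bound on its variable space into the exponent of a time-space trade-off. For monotone circuits, we have shown that reducing the depth from $S$ to $S^{1-\varepsilon}$ can already cost exponential size. The exponent cannot be raised to $1$, since a circuit of size $S$ has depth less than $S$.

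Two quantitative questions remain. We do not know whether the length in Theorem~\ref{thm:space} can be improved to $2^{\Omega(n)}$. Also, the space in that theorem is only a small power of the length $L$ of the short refutation, and one may ask for an exponential lower bound in space $L^{1-\varepsilon}$. Finally, our argument for space relies on random substitutions killing wide monomials. Extending it to cutting planes, or to the memory needed to evaluate a monotone circuit, would require a replacement for this step.

\end{document}
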